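\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\opi}{\overline{\pi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Equidistribution of words in unitary groups via polymatroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

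\begin{abstract}
We determine when the values of $d$ words at independent Haar random unitary $n\times n$ matrices
are close to $d$ independent Haar unitaries, in the Wasserstein distance for the normalized
Hilbert--Schmidt metric, as $n\to\infty$. This happens if and only if the words lie in no subgroup
of rank less than~$d$, and the distance is then $O(n^{-1/4}\sqrt{\log n})$.
This is the unitary counterpart of a conjecture of Alekseev, Schneider, and Thom on symmetric groups,
which was recently proved by Shomroni.

As corollaries, we compute the free entropy of a tuple of words in the presence of the generators,
and show that a random flat unitary connection on the negative boundary of a taut sutured handlebody
is close to one that extends over the handlebody.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be the free group on a finite set $B$ of $r$ letters. A tuple $w=(w_1,\dots,w_d)$ of
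elements of $\F$ defines a \emph{word map}
\[
w\colon \U(n)^B\to\U(n)^d .
\]
We denote by $\lambda_n$ the Haar probability measure on $\U(n)$, and by $\mu_{w,n}$ the image of
$\lambda_n^B$ under~$w$. We write $\|\cdot\|$ for the Euclidean norm of a vector, a matrix, or a
tuple of these, and equip $\U(n)^d$ with the normalized Hilbert--Schmidt metric
\[
\rho(A,A')=n^{-1/2}\|A-A'\|.
\]
Finally, $\cW_2(\mu,\nu)$ is the infimum of $(\E\,\rho(A,A')^2)^{1/2}$ over all couplings $(A,A')$
of $\mu$ and~$\nu$.

The image of a single non-trivial word is large. It is Zariski dense in every connected semisimple
algebraic group by Borel~\cite{Borel}, and metrically dense in classical groups of large rank by
Schneider and Thom~\cite{ST}. Much less is known about several words. Gerstenhaber and
Rothaus~\cite{GR} proved that $w$ is surjective when its matrix of exponent sums has rank~$d$, but
their degree argument does not apply to words in the commutator subgroup.
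Breuillard, Green, Guralnick, and Tao~\cite{BGGT} asked which pairs of words give dominant maps on
algebraic groups. By Voiculescu's asymptotic freeness theorem~\cite{V91}, the moments of $\mu_{w,n}$
and $\lambda_n^d$ have the same limits whenever the $w_i$ generate a free group of rank~$d$.
However, this does not imply that a typical point of $\U(n)^d$ is anywhere near the image of~$w$.
The condition that governs this is due to Dicks and Ventura~\cite{DV}; the notation is from
Jaikin-Zapirain~\cite{JZ}.

\begin{defn}
For a finitely generated subgroup $H\le\F$, let $\opi(H)$ be the least rank of a subgroup of $\F$
containing~$H$. We call $H$ \emph{compressed} if $\opi(H)$ is the rank of~$H$.
We call the tuple $w$ \emph{compressed} if its entries lie in no subgroup of rank less than~$d$;
equivalently, if it is a basis of a compressed subgroup.
\end{defn}

Alekseev, Schneider, and Thom~\cite[Conjecture~3]{AST} conjectured that compressed tuples
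equidistribute in the symmetric groups, in the transport distance for the normalized Hamming metric.
Shomroni~\cite[Theorem~3.42]{Sh} proved this. Our main result settles the same problem for
the unitary groups, where, to our knowledge, it was open already for $d=2$.

\begin{thm}\label{thm:main}
If $w$ is compressed, then there is a constant $C$ depending only on $w$ such that, for every $n\ge2$,
\[
\cW_2(\mu_{w,n},\lambda_n^d)\le C\,n^{-1/4}\sqrt{\log n}.
\]
If $w$ is not compressed, then there is an $\eps>0$ such that, for every $n$, the
$\eps$-neighborhood of the image of $w$ has Haar measure at most $2^{-n^2}$.
\end{thm}

So, for compressed $w$, no sequence of $1$-Lipschitz functions on $\U(n)^d$ can tell $w(U)$ from a Haar
random tuple. These functions may depend arbitrarily on~$n$; for example, they can be distances to
given sets, or optimal values of optimization problems. We do not know the optimal rate of convergence.

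\begin{ex}
Any two non-commuting words form a compressed pair. Hence, with high probability, a Haar random pair of
large unitary matrices is close to a pair of the form $([U,U'],[U^2,U'])$.
The triple $(x^2,xy,y^2)$ is a basis of a subgroup of index two in $\langle x,y\rangle$.
Its values are asymptotically free, but they do not equidistribute.
\end{ex}

Shomroni deduces equidistribution from a lower bound on Shannon entropy, by means of a transport
inequality, and we follow this plan. In $\U(n)$, the relative entropy of $\mu_{w,n}$ with respect to
Haar measure can be infinite for compressed~$w$. For instance, the two entries of $(x,yxy^{-1})$ always
have the same spectrum. We therefore add noise. A \emph{standard Gaussian} vector or matrix has
independent complex Gaussian entries of mean zero and variance one.

\begin{defn}\label{def:model}
Let $H\le\F$ be non-trivial and finitely generated, and let $\Gamma$ be its Stallings graph~\cite{St}.
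This is a finite connected directed graph with vertex set~$V$, a base vertex~$o$, and edge set
$E=\bigsqcup_{b\in B}E_b$. The source and target maps $s,t\colon E\to V$ are injective on each~$E_b$,
and reading labels along loops from right to left identifies $\pi_1(\Gamma,o)$ with~$H$.

Let $g_u$ for $u\in V$ and $U_b$ for $b\in B$ be independent Haar elements of $\U(n)$, and let $Z_e$ for
$e\in E$ be independent standard Gaussian matrices. For $a>0$ and $e\in E_b$, we set
\[
\sigma_e=g_{t(e)}U_b\,g_{s(e)}^*,\qquad Y_e=a\sigma_e+Z_e .
\]
Each $\sigma_e$ is Haar distributed, so the mutual information $J_n=I(\sigma_e;Y_e)$ depends only on $n$
and~$a$.
\end{defn}

\begin{thm}\label{thm:info}
There is a constant $C$ depending only on $\Gamma$ and $B$ such that, for all $n\ge1$ and $a>0$,
\[
I(\sigma;Y)\ge\bigl(|V|-1+\opi(H)\bigr)J_n-C\,n^{3/2}\log(2+an).
\]
In particular, if $H$ is compressed, then the relative entropy of the law of $Y$ with respect to the
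product of the laws of the $Y_e$ is at most $C\,n^{3/2}\log(2+an)$.
\end{thm}

The proof compares dimensions $n$ and $n-1$, as in the cavity method of Aizenman, Sims, and
Starr~\cite{ASS}. The change in information is expressed through the vectors $g_u\xi$, where $\xi$ is a
random vector. Their joint entropies give a set function on~$V$, to which one would like to apply
Shomroni's $\Gamma$-polymatroid theorem~\cite[Theorem~1.5]{Sh}. That theorem requires the function to
be invariant under moving along the edges of~$\Gamma$. The noise destroys this invariance, since $Y_e$
does not determine~$\sigma_e$, and the resulting error is of the same order as the quantity being estimated.

Our remedy is to enlarge the ground set from $V$ to $V\sqcup E$, by attaching to each edge $e$ the
\emph{transported vector} $\sigma_e g_{s(e)}\xi$. Invariance then holds exactly at the target end of
each edge. At the source end, it is replaced by a lower bound on the correlation of a pair of vectors.
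In Proposition~\ref{prop:graph}, we show that this is enough, and that no constant is lost.

\subsection{Applications to free entropy}

Let $u=(u_b)_{b\in B}$ be free Haar unitaries. For a weak-$*$ neighborhood $\mathcal N$ of the joint
$*$-distribution of $(w(u),u)$, let $M_n(\mathcal N)$ be the set of $A\in\U(n)^d$ such that the
$*$-distribution of $(A,U)$ lies in $\mathcal N$ for some $U\in\U(n)^B$. The unitary version of
Voiculescu's free entropy in the presence~\cite{V96} is
\[
\chi_{\mathrm u}(w(u):u)=\inf_{\mathcal N}\limsup_{n\to\infty}\,n^{-2}\log\lambda_n^d(M_n(\mathcal N))\le0 .
\]

\begin{cor}\label{cor:free}
If $w$ is compressed, then $\lambda_n^d(M_n(\mathcal N))\to1$ for every $\mathcal N$, so
$\chi_{\mathrm u}(w(u):u)=0$. Otherwise, $\chi_{\mathrm u}(w(u):u)=-\infty$.
\end{cor}

\subsection{Applications to sutured manifolds}

Let $(M,\gamma)$ be a balanced sutured manifold such that $M$ is a handlebody of genus $d\ge1$ and
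$R_\pm(\gamma)$ are connected. Then $\pi_1(R_-(\gamma))$ is free of rank~$d$. After choosing a basis, based
flat unitary connections on $R_-(\gamma)$ correspond to points of $\U(n)^d$.

\begin{cor}\label{cor:sutured}
If $(M,\gamma)$ is taut, then, for every $\eps>0$, a Haar random flat $\U(n)$-connection on $R_-(\gamma)$
is within distance $\eps$ of one that extends to a flat connection on~$M$, with probability tending to
one as $n\to\infty$.
\end{cor}

When $M$ is a rational homology product, every connection extends by~\cite{GR}.
Corollary~\ref{cor:sutured} needs no hypothesis on homology.

\subsection*{Organization}

We prove the combinatorial inequality in Section~\ref{sec:graph}. In Section~\ref{sec:noise}, we show that
little information is lost when a few random vectors are observed with noise. We introduce the
transported vectors and prove Theorem~\ref{thm:info} in Section~\ref{sec:cavity}. We deduce
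Theorem~\ref{thm:main} in Section~\ref{sec:main}, and the two corollaries in Section~\ref{sec:applications}.

\section{Supermodular functions on Stallings graphs}\label{sec:graph}

Let $\Gamma$ and $H$ be as in Definition~\ref{def:model}, and put
\[
\Omega=V\sqcup E,\qquad \kappa=|V|-1+\opi(H).
\]
Since $H$ has rank $|E|-|V|+1$, it is compressed if and only if $\kappa=|E|$.
Recall that a set function $K$ is \emph{supermodular} if $K(A\cup A')+K(A\cap A')\ge K(A)+K(A')$.
The following is a variant of~\cite[Theorem~1.5]{Sh}. Its proof adapts the one given there, which uses
Narayanan's principal partitions~\cite{Na}.

\begin{prop}\label{prop:graph}
Let $K\colon2^\Omega\to\R$ be supermodular and vanish on sets with at most one element. Let $c\ge0$,
and suppose that
\begin{enumerate}
\item\label{it:inv} $K(E')=K(t(E'))$ for every $b\in B$ and $E'\subset E_b$,
\item\label{it:pair} $K(\{s(e),e\})\ge c$ for every $e\in E$.
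\end{enumerate}
Then $K(\Omega)\ge\sum_{b\in B}K(E_b)+\kappa c$.
\end{prop}

\begin{proof}
For $A\subset\Omega$ and $\mu\ge0$, let
\[
\varphi_A(\mu)=\max_{\cP}\Bigl(\sum_{D\in\cP}K(D)-\mu\,(|A|-|\cP|)\Bigr),
\]
where $\cP$ runs over the partitions of~$A$. This function is piecewise linear. We have
$\varphi_A(0)=K(A)$ by supermodularity, and $\varphi_A(\mu)=0$ for large~$\mu$.
Outside a finite set of values of~$\mu$, all maximizing partitions have the same number $p_A(\mu)$ of
blocks, and $\varphi_A'(\mu)=p_A(\mu)-|A|$. Hence
\begin{equation}\label{eqn:integral}
K(A)=\int_0^\infty\bigl(|A|-p_A(\mu)\bigr)\,d\mu .
\end{equation}

Fix a $\mu>0$ that is not exceptional for any~$A$. We call a non-empty set $D$ \emph{dense} if
\[
K(D)-\sum_{i=1}^kK(D_i)>\mu(k-1)
\]
for every partition of $D$ into $k\ge2$ parts $D_1,\dots,D_k$. Every block of a maximizing partition is
dense, as otherwise splitting it would give a maximizing partition with more blocks.

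We claim that a dense subset $D$ of $A$ lies in a single block of any maximizing partition of~$A$.
Suppose that the blocks meeting $D$ are $A_1,\dots,A_k$, where $k\ge2$, and let $D_i=D\cap A_i$.
Apply supermodularity to $A_i$ and $D\cup A_1\cup\dots\cup A_{i-1}$, and sum over~$i$. This gives
\[
K(A_1\cup\dots\cup A_k)-\sum_iK(A_i)\ge K(D)-\sum_iK(D_i)>\mu(k-1).
\]
So merging these blocks improves the partition, which is a contradiction.

Choose maximizing partitions $\cP$ of $\Omega$ and $\cP_b$ of~$E_b$. By the claim, each block of $\cP_b$
lies in a block of~$\cP$. Thus $|\cP|\le|V|+\sum_b|\cP_b|$; i.e.,
\begin{equation}\label{eqn:large}
|\Omega|-p_\Omega(\mu)\ge\sum_b\bigl(|E_b|-p_{E_b}(\mu)\bigr).
\end{equation}

Now suppose that $\mu<c$. By~\eqref{it:pair}, each set $\{s(e),e\}$ is dense. Hence every block of $\cP$
contains a vertex, and, for $D\in\cP_b$, the set $s(D)$ lies in the same block of $\cP$ as~$D$.
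By~\eqref{it:inv} and the injectivity of $t$ on~$E_b$, the set $t(D)$ is dense, so it also lies in a single
block of~$\cP$. We obtain a graph $\Delta$ with vertex set $\cP$ and with $\cP_b$ as the set of edges labeled~$b$,
together with a surjective, label-preserving map $\Gamma\to\Delta$. The image of $\pi_1(\Delta)$ in $\F$
contains~$H$, so
\[
1+\sum_b|\cP_b|-|\cP|\ge\opi(H).
\]
Therefore, for $\mu<c$, we can add $\kappa$ to the right-hand side of~\eqref{eqn:large}.
The result follows by integrating over $\mu$ and using~\eqref{eqn:integral}.
\end{proof}

\section{Noisy observations of unitary matrices}\label{sec:noise}

In this section and the next, we fix $N\ge1$ and $a>0$, put
\[
\ell=\log(2+aN),
\]
and consider dimensions $n\le N$.

\subsection{Entropy}

We write $h$ for differential entropy and $\KL$ for relative entropy; see~\cite{CT} for the standard facts
used below. We only apply $h$ to variables of the form $S+Z$, where $\E\|S\|^2<\infty$ and $Z$ is an
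independent standard Gaussian. So all differential entropies are finite. We call $Z$ the \emph{noise}.

Conditional differential entropy is a submodular function of the set of variables. The \emph{total correlation}
\[
\TC(X_1,\dots,X_k\mid O)=\sum_ih(X_i\mid O)-h(X_1,\dots,X_k\mid O)
\]
is non-negative, and does not increase when we discard some coordinates of each~$X_i$.
Relative entropy is jointly convex, and the relative entropy between the laws of $x+Z$ and $x'+Z$ is
$\|x-x'\|^2$. Finally, suppose that $Z$ is independent of $(S,\Xi)$, and that $S$ lies in a complex subspace of
dimension at most $k$ that is determined by~$\Xi$. As Gaussians maximize entropy,
\begin{equation}\label{eqn:capacity}
I(S;S+Z\mid\Xi)\le k\log(1+\E\|S\|^2).
\end{equation}

\subsection{Replacing exact vectors by noisy ones}

\begin{lem}\label{lem:noisy}
Let $V$ be a finite set, let $k\ge1$ and $n\ge2k$, and let $g\in\U(n)^V$ be Haar distributed.
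Let $O=\Phi(g,\Xi)+Z$, where $g$, $\Xi$, and the noise $Z$ are independent. Suppose that
\begin{enumerate}
\item\label{it:lip} $\E\|\Phi(f,\Xi)-\Phi(f',\Xi)\|^2\le\Lambda a^2\|f-f'\|^2$ for all $f,f'\in\U(n)^V$,
\item\label{it:base} for every $\theta\in\U(n)$, the pairs $((g_u\theta)_u,O)$ and $(g,O)$ have the same law.
\end{enumerate}
Let $\eta_1,\dots,\eta_k\in\C^n$ be further independent standard Gaussians, let $W$ be a fixed subfamily
of the vectors $g_u\eta_i$, and let $\wt W=aW+Z'$ for independent noise~$Z'$. Then
\[
I(W;O)\le I(\wt W;O)+C(\Lambda+\ell),
\]
where $C$ depends only on $|V|$ and~$k$.
\end{lem}

\begin{proof}
Let $\eta$ be the $n\times k$ matrix with columns~$\eta_i$. As $\wt W$ and $O$ are independent given $(W,\eta)$,
\begin{equation}\label{eqn:three}
I(W;O)\le I(W,\eta;O)=I(\wt W;O)+I(\eta;O\mid\wt W)+I(W;O\mid\wt W,\eta).
\end{equation}

First, consider the middle term. Write $\eta=QG^{1/2}$, where $G=\eta^*\eta$ and $Q$ has orthonormal columns.
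Then $G$ is independent of $(Q,g,O)$. By~\eqref{it:base}, the law of $(O,\wt W)$ given $\eta$ depends only
on~$G$. Hence
\[
I(\eta;O\mid\wt W)\le I(\eta;O,\wt W)=I(G;O,\wt W)\le I(G;\wt W\mid Q,g,O).
\]
Given $Q$ and $g$, the family $W$ is a linear function of the $k\times k$ matrix~$G^{1/2}$. So the right-hand
side is at most $C\ell$ by~\eqref{eqn:capacity}.

Now consider the last term of~\eqref{eqn:three}. Let $\wh W$ be a conditionally independent copy of $W$ given
$(\wt W,\eta)$, and let $P_W$ be the law of $O$ given $(W,\eta)$. By convexity,
\[
I(W;O\mid\wt W,\eta)\le\E\,\KL(P_W\,\|\,P_{\wh W}).
\]
Since $\wt W/a$ is an estimator of~$W$, we have $\E[\|W-\wh W\|^2\mid\eta]\le2|V|kn/a^2$.

Two unit vectors $x$ and $x'$ in a complex $2$-plane are related by a special unitary transformation of that
plane at distance $\sqrt2\,\|x-x'\|$ from the identity. Moving one vector at a time, in a plane orthogonal to
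those already matched, we see that two orthonormal frames $A$ and $A'$ of at most $k$ vectors satisfy $A'=RA$
for some $R\in\U(n)$ with $\|R-1\|\le C\|A-A'\|$. For each $u\in V$, the vectors of $W$ and of $\wh W$ with
index $u$ have the same Gram matrix, which is a principal submatrix of~$G$. After orthonormalizing, we obtain
$R=(R_u)\in\U(n)^V$ that takes $W$ to $\wh W$ and satisfies
\[
\|R-1\|^2\le C\operatorname{tr}(G^{-1})\,\|W-\wh W\|^2 .
\]
Given $\eta$, left multiplication by $R$ takes the conditional law of $g$ given the value $W$ to its conditional
law given the value~$\wh W$. By~\eqref{it:lip} and joint convexity,
\[
\KL(P_W\,\|\,P_{\wh W})\le\Lambda a^2\|R-1\|^2 .
\]
The complex Wishart matrix $G$ satisfies $\E\operatorname{tr}(G^{-1})=k/(n-k)\le2k/n$. So the last term
of~\eqref{eqn:three} is at most~$C\Lambda$.
\end{proof}

\subsection{Splitting off a dimension}

We use the description of Haar measure by complex reflections; see~\cite{BNN,Ne}.
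Let $\mathbf e\in\C^n$ be the last basis vector. For a unit vector $v\ne\mathbf e$, let
\[
S(v)=1-\frac{(\mathbf e-v)(\mathbf e-v)^*}{1-\overline{v_n}} .
\]
This is unitary and takes $\mathbf e$ to~$v$. Furthermore, for $f\in\U(n-1)$,
\begin{equation}\label{eqn:equivariant}
S((f\oplus1)v)=(f\oplus1)S(v)(f\oplus1)^* .
\end{equation}
A Haar element $A\in\U(n)$ factors almost surely as
\begin{equation}\label{eqn:split}
A=S(A\mathbf e)(A'\oplus1),
\end{equation}
where $A\mathbf e$ is uniform on the unit sphere, and $A'\in\U(n-1)$ is Haar distributed and independent of it.

\begin{lem}\label{lem:edge}
Let $n\ge2$, let $A\in\U(n)$ be Haar distributed, and let $\xi$, $z$, $z'$, and $Z$ be independent standard
Gaussians. Then
\[
c_n:=I(a\xi+z,\ aA\xi+z';\ aA+Z)\ge J_n-J_{n-1}-C\ell
\]
for an absolute constant~$C$.
\end{lem}

\begin{proof}
Let $Y=aA+Z$. Given $A\mathbf e$, observing $Y$ is equivalent to observing $S(A\mathbf e)^*Y$, which is
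$a(A'\oplus1)$ plus noise. So $J_n=I(A\mathbf e;Y)+J_{n-1}$. By the right invariance of Haar measure and of the
noise,
\[
I(A\mathbf e;Y)=I(A\xi;Y\mid\xi)=I(\xi,A\xi;Y).
\]
We can realize $(A,\xi,A\xi)$ as $(g_1g_2^*,g_2\eta,g_1\eta)$, where $g_1$ and $g_2$ are Haar distributed and
$\eta$ is standard Gaussian. The result now follows from Lemma~\ref{lem:noisy} with $k=1$ and $\Lambda=2$.
\end{proof}

\section{The information inequality}\label{sec:cavity}

In this section, we prove Theorem~\ref{thm:info}. Constants denoted by $C$ depend only on $\Gamma$ and~$B$.
We put $n_0=2r+2$, and assume that $n_0\le n\le N$.

\subsection{Pins and transported vectors}

We first add some further observations to those in Definition~\ref{def:model}. Their purpose is to make the
letters of $B$ almost independent in Lemma~\ref{lem:insert}. This is the pinning technique of
Montanari~\cite{Mo} and of Raghavendra and Tan~\cite{RT}.

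\begin{defn}
Let $\xi_1,\xi_2,\dots$ be independent standard Gaussians in~$\C^n$. The $j$-th \emph{pin} is
\[
P_j=(a\,g_u\xi_j+z_{j,u})_{u\in V},
\]
where the $z_{j,u}$ are independent noises. For $m\ge0$, we write $O_{n,m}=(Y,P_1,\dots,P_m)$. We let
$I_{n,m}$ be $h(O_{n,m})$ minus the entropy of the noise in~$O_{n,m}$.
\end{defn}

Thus $I_{n,m}\ge0$ and $I_{n,0}=I(\sigma;Y)$. For $\theta\in\U(n)$, the substitution
\begin{equation}\label{eqn:substitution}
(g_u,U_b,\xi_j)\mapsto(g_u\theta,\ \theta^*U_b\theta,\ \theta^*\xi_j)
\end{equation}
preserves the law of these variables and does not change~$O_{n,m}$. It follows that $O_{n,m}$ satisfies the
hypotheses of Lemma~\ref{lem:noisy} with $\Lambda\le C(m+1)$. Here we use that
$\E\|(f-f')\xi_j\|^2=\|f-f'\|^2$ for fixed matrices $f$ and~$f'$.

\begin{defn}
Let $\xi\in\C^n$ be another independent standard Gaussian. For $u\in V$ and $e\in E_b$, let
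\[
T_u=g_u\xi,\qquad T_e=\sigma_eT_{s(e)}=g_{t(e)}U_b\xi .
\]
For $\omega\in\Omega$, let $X_\omega=aT_\omega+z_\omega$, with independent noises~$z_\omega$. For
$A\subset\Omega$, we define
\[
K_{n,m}(A)=\sum_{\omega\in A}h(X_\omega)-h(X_A\mid O_{n,m})=I(X_A;O_{n,m})+\TC\bigl((X_\omega)_{\omega\in A}\bigr).
\]
Finally, we set $L_{n,m}=\sum_bK_{n,m}(E_b)$.
\end{defn}

\begin{lem}\label{lem:delete}
We have $I(T;O_{n,m})\ge L_{n,m}+\kappa c_n-C\ell$.
\end{lem}

\begin{proof}
We abbreviate $K=K_{n,m}$ and $O=O_{n,m}$, and check the hypotheses of Proposition~\ref{prop:graph}.
The function $K$ is supermodular. Each $T_\omega$ is a standard Gaussian independent of~$O$, so $K$ vanishes on
singletons. The vector $U_b\xi$ is a standard Gaussian independent of $(g,U,O)$, and $t$ is injective on~$E_b$.
Hence $(X_{E'},O)$ and $(X_{t(E')},O)$ have the same law for $E'\subset E_b$, which gives
condition~\eqref{it:inv} of the proposition. Furthermore,
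\[
K(\{s(e),e\})\ge I(X_{s(e)},X_e;Y_e)=c_n,
\]
since $T_{s(e)}$ is independent of the Haar matrix~$\sigma_e$. We conclude that $K(\Omega)\ge L_{n,m}+\kappa c_n$.

As $I(T;O)\ge I(X_\Omega;O)$, it remains to show that the total correlation of the $X_\omega$ is at most~$C\ell$.
Let $\eta$ be the matrix with columns $\xi$ and $U_b\xi$ for $b\in B$, and write $\eta=QG^{1/2}$ with
$G=\eta^*\eta$. Let $X^u$ consist of $X_u$ and the $X_e$ with $t(e)=u$. Given $\eta$, the families $X^u$ are
independent, and their laws depend only on~$G$. So
\[
h(X_\Omega)\ge\sum_uh(X^u\mid G).
\]
The frame $g_uQ$ is independent of~$G$. Given this frame, $X^u$ is a linear function of $G^{1/2}$ plus noise.
Hence $I(G;X^u)\le I(G;X^u\mid g_uQ)\le C\ell$ by~\eqref{eqn:capacity}, and
$h(X^u\mid G)\ge h(X^u)-C\ell$.

The columns of $\eta$ have independent uniform directions and the common length~$\|\xi\|$, and the edges
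entering $u$ have distinct labels. So the members of $X^u$ are independent given~$\|\xi\|$. Finally,
$I(\|\xi\|;X_\omega)\le C\ell$, by conditioning on the direction of $T_\omega$ and applying~\eqref{eqn:capacity}.
Therefore $h(X_\Omega)\ge\sum_\omega h(X_\omega)-C\ell$.
\end{proof}

\subsection{Comparing dimensions $n$ and $n-1$}

Let $\eta_b\in\C^n$ for $b\in B$ be independent standard Gaussians, independent of everything above. We write
$W^{(n)}$ for the family of vectors $W_e=g_{t(e)}\eta_b$, where $e\in E_b$ and $b\in B$.

\begin{lem}\label{lem:step}
For $n>n_0$, we have
\[
I_{n,m}\ge I_{n-1,m}+I(T;O_{n,m})-I(W^{(n-1)};O_{n-1,m}).
\]
\end{lem}

\begin{proof}
Let $O=O_{n,m}$. Apply~\eqref{eqn:substitution} with a matrix $\theta$ that depends on $\xi$ and satisfies
$\theta\mathbf e=\xi/\|\xi\|$. This shows that the law of $(T,O)$ is unchanged if we replace $\xi$ by
$\|\xi\|\mathbf e$, and we do so. Using~\eqref{eqn:split}, write
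\[
g_u=S(x_u)(g_u'\oplus1),\qquad U_b=S(v_b)(U_b'\oplus1),
\]
where $x_u=g_u\mathbf e$ and $v_b=U_b\mathbf e$. All the $x_u$, $g'_u$, $v_b$, and $U'_b$ are independent.
For $e\in E_b$, let
\[
y_e=(g'_{t(e)}\oplus1)v_b,\qquad\sigma'_e=g'_{t(e)}U'_b(g'_{s(e)})^* .
\]
Then $T_u=\|\xi\|x_u$ and $T_e=\|\xi\|S(x_{t(e)})y_e$, so $T$ carries the same information as $(\|\xi\|,x,y)$.
By~\eqref{eqn:equivariant},
\[
\sigma_e=S(x_{t(e)})\,S(y_e)\,(\sigma'_e\oplus1)\,S(x_{s(e)})^* .
\]

Replace $Y_e$ by $S(y_e)^*S(x_{t(e)})^*Y_eS(x_{s(e)})$, and multiply the $u$-th component of each pin by
$S(x_u)^*$. This is a unitary change of coordinates determined by~$T$. It preserves $h(O\mid T)$, and the new
noise is standard Gaussian and independent of all the other variables.

Let $O'$ consist of the upper left $(n-1)\times(n-1)$ blocks of the new matrices and the first $n-1$
coordinates of the new pins. This is precisely the observation $O_{n-1,m}$ built from $g'$, $U'$, and the first
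$n-1$ coordinates of the~$\xi_j$. The remaining coordinates contribute at least the entropy of their noise to
$h(O\mid T)$. Moreover, $(\|\xi\|,x)$ is independent of $(y,O')$, so
\[
h(O'\mid T)=h(O')-I(y;O').
\]
Since $h(O)=I(T;O)+h(O\mid T)$, we obtain
\[
I_{n,m}\ge I(T;O)+I_{n-1,m}-I(y;O').
\]

Finally, we can write $v_b=(\sqrt{1-|D_b|^2}\,\eta_b/\|\eta_b\|,\,D_b)$, where $\eta_b\in\C^{n-1}$ is a
standard Gaussian independent of the scalar~$D_b$. Then $y$ is a function of the vectors
$g'_{t(e)}\eta_b$ and of the~$D_b$. The latter are independent of these vectors and of~$O'$. Hence
$I(y;O')\le I(W^{(n-1)};O_{n-1,m})$.
\end{proof}

\begin{lem}\label{lem:insert}
There are numbers $\tau_{n,m}\ge0$ with $\sum_{m\ge0}\tau_{n,m}\le Cn\ell$ such that
\[
I(W^{(n)};O_{n,m})\le L_{n,m}+\tau_{n,m}+C(m+\ell).
\]
\end{lem}

\begin{proof}
Let $O=O_{n,m}$, and let $\wt W$ be $aW^{(n)}$ plus noise. By Lemma~\ref{lem:noisy},
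\[
I(W^{(n)};O)\le I(\wt W;O)+C(m+\ell).
\]
Let $\wt W_b$ be the part of $\wt W$ indexed by~$E_b$. Since $h(\wt W)\le\sum_bh(\wt W_b)$,
\[
I(\wt W;O)\le\sum_bI(\wt W_b;O)+\TC\bigl((\wt W_b)_{b\in B}\mid O\bigr).
\]
The pair $(\wt W_b,O)$ has the same law as $(X_{E_b},O)$, so the sum on the right is at most~$L_{n,m}$.

We can realize the $r$ families $\wt W_b$ as subfamilies of the $r$ pins $P_{m+1},\dots,P_{m+r}$, one in each.
So the last term is at most
\[
\tau_{n,m}:=\TC(P_{m+1},\dots,P_{m+r}\mid O).
\]
Let $\delta_m=h(P_{m+1}\mid O_{n,m})$. The pins are exchangeable given~$Y$, so $\delta_m$ is non-increasing
in~$m$, and
\[
\tau_{n,m}=\sum_{i=0}^{r-1}(\delta_m-\delta_{m+i})\le r(\delta_m-\delta_{m+r}).
\]
Each coordinate of a pin has variance $1+a^2$. Hence all the $\delta_m$ lie in an interval of length
$|V|n\log(1+a^2)$, and the bound on $\sum_m\tau_{n,m}$ follows by telescoping.
\end{proof}

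\begin{proof}[Proof of Theorem~\ref{thm:info}]
We prove the theorem in dimension~$N$. As $J_N\le N^2\log(1+a^2)$, we may assume that $N>n_0$.
Combining Lemmas~\ref{lem:edge}, \ref{lem:delete}, \ref{lem:step}, and~\ref{lem:insert}, we obtain
\[
I_{n,m}-L_{n,m}\ge I_{n-1,m}-L_{n-1,m}+\kappa(J_n-J_{n-1})-\tau_{n-1,m}-C(m+\ell)
\]
for $n_0<n\le N$. We have $L_{N,m}\ge0$ and $I_{n_0,m}\ge0$. Both $J_{n_0}$ and $L_{n_0,m}$ are at most
$C\ell$; for the latter, note that $K_{n,m}(A)\le|A|n\log(1+a^2)$. Summing over $n$ gives
\[
I_{N,m}\ge\kappa J_N-\sum_{n=n_0}^{N-1}\tau_{n,m}-CN(m+\ell).
\]
By Lemma~\ref{lem:insert}, there is an $m\le\sqrt N$ for which the sum is at most $CN^{3/2}\ell$.
Furthermore,
\[
I_{N,m}\le I_{N,0}+m|V|N\log(1+a^2).
\]
It follows that $I(\sigma;Y)=I_{N,0}\ge\kappa J_N-CN^{3/2}\ell$.

The relative entropy of the law of $Y$ with respect to the product of its marginals is
\[
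\sum_eh(Y_e)-h(Y)=|E|J_N-I(\sigma;Y).
\]
This gives the second claim, since $\kappa=|E|$ when $H$ is compressed.
\end{proof}

\section{Equidistribution of word maps}\label{sec:main}

We recall the statement of Theorem~\ref{thm:main}.

\begin{thm*}
If $w$ is compressed, then $\cW_2(\mu_{w,n},\lambda_n^d)\le C\,n^{-1/4}\sqrt{\log n}$ for $n\ge2$.
Otherwise, there is an $\eps>0$ such that the $\eps$-neighborhood of the image of $w$ has Haar measure at most
$2^{-n^2}$ for every~$n$.
\end{thm*}

We need the following transport inequality. Haar measure on $\U(n)$, with the Riemannian metric induced by
$\|\cdot\|$, satisfies a logarithmic Sobolev inequality with constant $6/n$; see Meckes and
Meckes~\cite[Theorem~15]{MM}. By Otto and Villani~\cite{OV}, it therefore satisfies a quadratic
transport--entropy inequality with constant $O(1/n)$. Talagrand~\cite{Ta} proved such an inequality for Gaussian
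measures, and showed that these inequalities pass to products. Hence there is an absolute constant $c>0$ with
the following property. Let $\wh Q$ be the law of $(A,Z)$, where $A\in\U(n)^E$ is Haar distributed and $Z$ is an
independent tuple of standard Gaussian matrices. Then every probability measure $\wh P$ has a coupling
$((A',Z'),(A,Z))$ with $\wh Q$ such that
\begin{equation}\label{eqn:transport}
c\,\E\bigl[n\|A-A'\|^2+\|Z-Z'\|^2\bigr]\le\KL(\wh P\,\|\,\wh Q).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First, suppose that $w$ is a basis of a compressed subgroup~$H$. We apply Theorem~\ref{thm:info} with $a=n$.
Let $P$ be the law of~$Y$, and let $Q$ be the law of $aA+Z$, which is the product of the marginals of~$P$. Then
\[
\KL(P\,\|\,Q)\le Cn^{3/2}\log n .
\]
Let $\wh P$ have density $(dP/dQ)(aA+Z)$ with respect to~$\wh Q$. It has the same relative entropy, and its image
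under $(A,Z)\mapsto aA+Z$ is~$P$. By~\eqref{eqn:transport}, we can couple $Y$ and $aA+Z$ so that
\[
\E\|Y-(aA+Z)\|^2\le C(a^2/n+1)\,n^{3/2}\log n .
\]
Both $Y-a\sigma$ and $Z$ have mean square norm $|E|n^2$. Gluing the couplings and dividing by $a^2=n^2$, we obtain a
coupling of $\sigma$ and $A$ with
\begin{equation}\label{eqn:coupling}
\E\|\sigma-A\|^2\le Cn^{1/2}\log n .
\end{equation}

Represent each $w_i$ by a loop in $\Gamma$ based at~$o$. Taking holonomies along these loops gives a map
\[
\Psi\colon\U(n)^E\to\U(n)^d
\]
that is Lipschitz with a constant independent of~$n$. The loops form a basis of $\pi_1(\Gamma,o)$, and together
with the edges of a spanning tree they form a basis of the free group on~$E$. Automorphisms of a free group
preserve the product Haar measure, as Nielsen moves do. So $\Psi(A)$ has law~$\lambda_n^d$. On the other hand,
$\Psi(\sigma)=g_o\,w(U)\,g_o^*$ has law $\mu_{w,n}$, because this measure is invariant under simultaneous
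conjugation. The first claim now follows from~\eqref{eqn:coupling}.

Now suppose that the $w_i$ lie in a subgroup of rank $p<d$. Then the image of $w$ is contained in the image of a
word map $\U(n)^p\to\U(n)^d$, whose Lipschitz constant is independent of~$n$.

The exponential map is $1$-Lipschitz, and it maps the ball of radius $\pi\sqrt n$ in the $n^2$-dimensional Lie
algebra onto~$\U(n)$. So, for $0<\eps\le1$, the image of $w$ is covered by at most $(C/\eps)^{pn^2}$ balls of
$\rho$-radius~$\eps$. A $\rho$-ball of radius $\eps$ about the identity of $\U(n)$ lies in the image of the
Euclidean ball of radius $\pi\eps\sqrt n/2$, which has volume at most $(C\eps/\sqrt n)^{n^2}$. The volume of
$\U(n)$ is
\[
\frac{(2\pi)^{n(n+1)/2}}{1!\,2!\cdots(n-1)!}\ge n^{-n^2/2}.
\]
Hence a ball of radius $2\eps$ in $\U(n)^d$ has Haar measure at most $(C\eps)^{dn^2}$. Altogether,
\begin{equation}\label{eqn:small}
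\lambda_n^d\bigl(\{A:\rho(A,\operatorname{im}w)\le\eps\}\bigr)\le(C\eps^{\,d-p})^{n^2},
\end{equation}
and it suffices to take $\eps$ small.
\end{proof}

\section{Applications}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
Suppose that $w$ is compressed. By Theorem~\ref{thm:main}, there is a coupling of Haar random tuples
$A\in\U(n)^d$ and $U\in\U(n)^B$ such that $\rho(A,w(U))\to0$ in probability. The $*$-distribution of $U$
converges in probability to that of~$u$ by~\cite{V91}. Normalized traces of words in unitaries are Lipschitz
for~$\rho$, uniformly in~$n$. Hence the $*$-distribution of $(A,U)$ lies in any given $\mathcal N$ with
probability tending to one.

For every $\eps>0$, there is a neighborhood $\mathcal N$ that forces $\rho(A,w(U))\le\eps$. If $w$ is not
compressed, then~\eqref{eqn:small} gives $\chi_{\mathrm u}(w(u):u)\le\log(C\eps)$ for every $0<\eps\le1$.
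\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sutured}]
Let $\F=\pi_1(M)$, and let $w=(w_1,\dots,w_d)$ be the image of the chosen basis of $\pi_1(R_-(\gamma))$.
The connections that extend over $M$ form the image of~$w$. By Theorem~\ref{thm:main}, it suffices to show that
$w$ is compressed.

Herrmann~\cite{He} proved that a connected irreducible balanced sutured manifold with infinite fundamental
group, and with $R_\pm(\gamma)$ and $\gamma$ incompressible, is taut if and only if all $\ell^2$-Betti numbers
of $(M,R_-(\gamma))$ vanish. This applies here: the surfaces $R_\pm(\gamma)$ are incompressible by tautness, and
so is~$\gamma$, because they are not disks.

Both $M$ and $R_-(\gamma)$ are homotopy equivalent to wedges of $d$ circles. So the vanishing means that the
$d\times d$ Fox matrix of $w$ acts injectively on $\ell^2(\F)^d$. If the $w_i$ lay in a subgroup generated by
$p<d$ elements, then this operator would factor through $\ell^2(\F)^p$, by the chain rule for Fox derivatives.
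This is impossible, as $\ell^2(\F)^p$ has von Neumann dimension $p<d$. Hence $w$ is compressed.
\end{proof}

\end{document}
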